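\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Remark}{Remark}

\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\bbP{\mathbb P}
\newcommand\bbT{\mathbb T}
\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\pa{\partial}
\newcommand\hgt{\operatorname{ht}}
\newcommand\Id{\operatorname{Id}}
\newcommand\SU{\operatorname{SU}}
\newcommand\U{\operatorname{U}}
\renewcommand\Re{\operatorname{Re}}

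\begin{document}
\title[Uniqueness for one-loop asymptotics]{Uniqueness of complete hyperk\"ahler metrics with one-loop asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gibbons--Manton metric, and more generally the one-loop metric of a three-dimensional gauge theory, describes a hyperk\"ahler manifold only in the generic directions at infinity, and only up to exponentially small terms. Under mild conditions on the gauge group and the masses, we show that at most one complete hyperk\"ahler manifold has a given one-loop metric as its expansion in these directions. Nothing is assumed about the other directions, the topology or the symmetries. For the Gibbons--Manton metric, the term of order $1/r$ is already enough to single out the moduli space of $\SU(2)$-monopoles, in every charge. As an application, we obtain a positive mass theorem whose equality case characterizes this moduli space among spin manifolds of non-negative scalar curvature.
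\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Many of the complete hyperk\"ahler manifolds coming from gauge theory look at infinity like a torus bundle over a flat cone, as long as one stays away from certain walls. The basic example is the moduli space $\cM_k$ of framed $\SU(2)$-monopoles of charge $k$ on $\bbR^3$. A generic point far out in $\cM_k$ consists of $k$ particles, each with a phase, located at distant points $\mathbf x_1,\ldots,\mathbf x_k$. Gibbons and Manton \cite{GM} approximated the $L^2$-metric in this region by the torus invariant hyperk\"ahler metric whose potential is, in suitable units, the quadratic form
\begin{equation}\label{int.1}
V(\xi,\xi)=\sum_i\xi_i^2-\sum_{i<j}\frac{(\xi_i-\xi_j)^2}{|\mathbf x_i-\mathbf x_j|},\qquad \xi\in\bbR^k.
\end{equation}
Bielawski \cite{Bi1} proved that the error is exponentially small. Near the walls $\mathbf x_i=\mathbf x_j$, the particles form clusters and the geometry is much more involved \cite{KS}. According to \cite{FKS}, it is that of a quasi-fibered boundary metric, for which \eqref{int.1} describes only the interior of one boundary hypersurface. The low energy analysis of Dirac operators of Kottke and Rochon \cite{KR} was designed to deal with the other hypersurfaces, with the predictions of $S$-duality in mind.

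Another prediction of duality concerns the metric itself. Seiberg and Witten \cite{SW} for $k=2$, and Chalmers and Hanany \cite{CH} in general, identified $\cM_k$ with the Coulomb branch of the three-dimensional $N=4$ gauge theory with group $\U(k)$. Perturbation theory gives \eqref{int.1}, and the identification rests on the expectation that a complete hyperk\"ahler metric is determined by this information. The expectation is not a local statement. The Gibbons--Manton metric is itself hyperk\"ahler, and it differs from the monopole metric by instanton terms \cite{FT} that no expansion in $1/r$ can see.

In dimension four the question is well understood. Atiyah and Hitchin \cite{AH} characterized their metric among those invariant under $\operatorname{SO}(3)$, and ALF gravitational instantons were classified by Minerbe \cite{Mi1} and by Chen and Chen \cite{CC1,CC2}. In higher dimension, Bielawski \cite{Bi3} classified the complete examples of finite topological type with a torus action of maximal rank. The complex varieties underlying Coulomb branches were constructed in \cite{BDG,BFN}, and Bielawski and Foscolo \cite{BF} expect them and their generalizations to account for all higher dimensional analogues of ALF spaces. The purpose of this paper is to prove the uniqueness expected in physics, among \emph{all} complete hyperk\"ahler manifolds and with no information near the walls.

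To state the results, let $G$ be a compact connected Lie group. Let $\fh$ be the Lie algebra of a maximal torus, $n=\dim\fh$, $\Lambda\subset\fh$ the lattice of cocharacters and $W$ the Weyl group. Fix an invariant inner product on $\fh$ and set $B=\fh\otimes\bbR^3$. The matter content is a finite family of affine maps
$$
\ell_a:B\to\bbR^3,\qquad \ell_a(b)=\mu_a(b)+m_a,\qquad \mu_a\in\Lambda^*\setminus\{0\},\quad m_a\in\bbR^3,
$$
which is invariant under $W$ up to signs. The \textbf{one-loop metric} is the torus invariant hyperk\"ahler metric with potential
\begin{equation}\label{int.2}
V=\langle\cdot,\cdot\rangle+\sum_a\frac{\mu_a^2}{2|\ell_a(b)|}-\sum_{\alpha>0}\frac{\alpha^2}{|\alpha(b)|},
\end{equation}
where the last sum is over the positive roots. We assume that
\begin{equation}\label{int.3}
\text{roots and coroots are primitive in $\Lambda^*$ and $\Lambda$, and no $\ell_a$ is a multiple of a root.}
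\end{equation}
The first condition holds for all products of unitary groups, and the second one as soon as no $m_a$ vanishes for which $\mu_a$ is parallel to a root. Definition~\ref{mod.2} says what it means for a manifold to be asymptotic to this metric. It involves only closed cones of $B$ that avoid the walls.

\begin{Theorem}\label{int.4}
Suppose that \eqref{int.3} holds. If two complete connected hyperk\"ahler manifolds are asymptotic to infinite order to the same one-loop model, then there is a triholomorphic isometry between them.
\end{Theorem}

This covers in particular the asymptotic metrics of $\SU(N)$-monopoles with maximal symmetry breaking \cite{LWY,Bi2}, which correspond to linear quivers. For $\SU(2)$-monopoles, we need much less than the full expansion.

\begin{Theorem}\label{int.5}
Let $M$ be a complete connected hyperk\"ahler manifold which is asymptotic to the Gibbons--Manton model of charge $k$ with an error $O(r^{-1-\delta})$ for some $\delta>0$. Then $M$ is triholomorphically isometric to $\cM_k$.
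\end{Theorem}

With control in all directions, one can also dispense with the hyperk\"ahler assumption.

\begin{Corollary}\label{int.6}
For $k\ge2$, a complete spin manifold with non-negative scalar curvature which is asymptotic to $\cM_k$ has non-negative mass. If the mass vanishes, the manifold is isometric to $\cM_k$.
\end{Corollary}

The decay conditions and the definition of the mass are given in Theorem~\ref{pm.1}.

\begin{Remark}
These are uniqueness results. We do not prove that every one-loop model has a completion, and we do not treat the cases excluded by \eqref{int.3}. The only fact about $\cM_k$ that we use, apart from its completeness, is the theorem of Bielawski recalled in \S\ref{mono.0}.
\end{Remark}

The proof starts at low energy, with the Dolbeault--Dirac operator acting on sections of polynomial growth. No parametrix is available, since the geometry near the walls is unknown. However, the walls have codimension three and the metric is Ricci-flat, so the three circles method of Ding \cite{Di} and Xu \cite{Xu} can be used instead. A dimension count then produces a holomorphic integrable system on the twistor space. Its rank one case is the quadratic function of Chen and Chen \cite[Theorem~4.25]{CC1}.

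We next linearize this system by wave operators, one for each chamber. The transitions between chambers turn out to be exactly rational, as in the abelianization of \cite{BDG}. Now the quadratic Hamiltonian has a complete flow, and this carries the transitions from large momenta to small ones, where they determine the instanton terms. As in \cite[Theorem~5.26]{BFN}, it is enough to do this at a generic point of each root hyperplane. The two twistor spaces are then isomorphic near the lines of collinear configurations.

We describe the models in \S\ref{mod.0} and construct the integrable system in \S\ref{har.0}. Theorem~\ref{int.4} is proved in \S\ref{wave.0}, Theorem~\ref{int.5} in \S\ref{mono.0} and Corollary~\ref{int.6} in \S\ref{pm.0}.

\numberwithin{equation}{section}

\section{One-loop metrics}\label{mod.0}

We identify $\fh$ with $\fh^*$ using the inner product. Let $T=\operatorname{Hom}(\Lambda,\U(1))$ and $\bbT=\operatorname{Hom}(\Lambda,\bbC^*)$. We write $p^\lambda$ for the value of $p\in\bbT$ at $\lambda\in\Lambda$, so that $\log|p|\in\fh$. Let $\cL$ consist of the $\ell_a$, with charge $e_\ell=1$, and of the positive roots, with charge $e_\ell=-2$. The linear part of $\ell\in\cL$ is denoted by $\mu_\ell$.

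Over the complement of the zero sets of the $\ell\in\cL$, there is a principal $T$-bundle $\cP$ with a connection $\vartheta$ such that the form
\begin{equation}\label{mod.1}
\omega^0_1=db_1\wedge\vartheta+V(db_2\wedge db_3)
\end{equation}
and its cyclic permutations $\omega^0_2,\omega^0_3$ are closed \cite{HKLR}. Where $V>0$, these are the K\"ahler forms of the hyperk\"ahler metric $V(db,db)+V^{-1}(\vartheta,\vartheta)$. A \textbf{one-loop model} consists of these data and of a lift of the action of $W$ to $\cP$ which preserves the $\omega^0_i$ and is compatible with the action of $W$ on $T$.

The \textbf{walls} are the origin and the subspaces $\ker\mu_\ell\otimes\bbR^3$. Their complement $B^\circ$ is simply connected, and $W$ acts freely on it. A \textbf{free cone} is a closed cone contained in $B^\circ\cup\{0\}$. We set $r=|b|$.

\begin{definition}\label{mod.2}
A hyperk\"ahler manifold $(M,g,\omega_i)$ is \textbf{asymptotic to the model with error} $O(r^{-1-\delta})$ if there are a $W$-invariant open set $\Omega\subset B^\circ$, containing all but a bounded part of each free cone, and an open embedding $\cP|_\Omega/W\to M$ such that, over each free cone,
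$$
\nabla^j(\omega_i-\omega_i^0)=O(r^{-1-\delta-j})\quad\text{for all } j\ge0.
$$
It is asymptotic \textbf{to infinite order} if this holds for all $\delta$, with the same embedding.
\end{definition}

Shrinking $\Omega$, we will suppose that it is connected and simply connected. Estimates such as $O(r^{-\infty})$ are always meant to hold for all derivatives as well.

Recall from \cite{HKLR} that the twistor space $\cZ=M\times\bbP^1$ is a complex manifold. It has a real structure $\tau$ and a fiberwise holomorphic symplectic form $\sigma$ with values in $\cO(2)$. The twistor lines $\{m\}\times\bbP^1$ are real and have normal bundle $\cO(1)^{2n}$. We use the affine coordinate $\zeta$ on $\bbP^1$. Writing $w=b_2+ib_3$, set
$$
z=w+2b_1\zeta-\overline w\zeta^2\in\fh_\bbC,\qquad x=b\cdot n_\zeta\in\fh,\qquad n_\zeta=\frac{(1-|\zeta|^2,-2\zeta)}{1+|\zeta|^2}\in\bbR\oplus\bbC.
$$
For fixed $\zeta$, the pair $(z,x)$ is a linear coordinate system on $B$. We write $\ell(z)$ for the same quadratic expression in $\zeta$ formed from $\ell(b)\in\bbR^3$.

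Let $C$ be a chamber of the arrangement $\{\mu_\ell=0\}$ in $\fh$, and choose the signs of the $\ell$ so that $\mu_\ell>0$ on $C$. Multiplying the standard twistor coordinates of $\bbR^3\times\mathbb S^1$ and of $\bbR^4$ gives a $T$-equivariant holomorphic map $p_C$ to $\bbT$ with
\begin{equation}\label{mod.3}
|p_C^\lambda|=e^{\langle\lambda,\,b_1-\Re(\overline w\zeta)\rangle}\prod_{\ell\in\cL}\big((1+|\zeta|^2)(|\ell|+\ell\cdot n_\zeta)\big)^{e_\ell\mu_\ell(\lambda)/2}.
\end{equation}
It is defined wherever no factor vanishes. The functions $(\zeta,z,p_C)$ are holomorphic coordinates on the twistor space of the model, and $\sigma=dz\wedge d\log p_C$ after normalization. Hamiltonian vector fields are normalized by $H_f\log p_C=\pa f/\pa z$.

Since $(1+|\zeta|^2)^2(|\ell|^2-(\ell\cdot n_\zeta)^2)=|\ell(z)|^2$, we have for another chamber $C'$, up to a constant factor,
\begin{equation}\label{mod.4}
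p_{C'}=S_{CC'}(z)\,p_C,\qquad S_{CC'}(z)^\lambda=\prod_{\ell\ \text{separating}\ C,C'}\ell(z)^{-e_\ell\mu_\ell(\lambda)}.
\end{equation}
We absorb the constant in $S_{CC'}$. In the chart at $\zeta=\infty$, the coordinate $p_C^\lambda$ is replaced by
\begin{equation}\label{mod.5}
\zeta^{-\sum e_\ell\mu_\ell(\lambda)}e^{-\langle\lambda,z\rangle/\zeta}\,p_C^\lambda.
\end{equation}
Finally, an element of $W$ carries $(z,p_C)$ to the coordinates of the image chamber by its linear action, followed by a translation in $\bbT$. This translation is constant, since it is a holomorphic function on the total space of $\cO(2)\otimes\fh_\bbC$.

\section{Harmonic sections of polynomial growth}\label{har.0}

From now on, $M$ is complete, connected and asymptotic to the model, and $o\in M$ is a base point. In this section and the next one, the asymptotics hold to infinite order. We first show that the region about which nothing is assumed is small.

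\begin{lemma}\label{har.1}
As $R\to\infty$, the space $(M,R^{-2}g,o)$ with the measure $R^{-3n}\operatorname{vol}$ converges to $B/W$ with a multiple of the Lebesgue measure that depends only on the model. Over compact subsets of $B^\circ$, the convergence is given by $b/R$. Moreover, $\pi_1(\cP|_\Omega/W)\to\pi_1(M)$ is onto.
\end{lemma}
\begin{proof}
Fix $b_0\in B^\circ$, $K>0$ and a small $\eta>0$, and let $m_R$ be a point over $Rb_0$. Call a point of the ball $B(m_R,KR)$ bad if a minimizing geodesic from $m_R$ to it leaves the region where $b$ is at distance more than $\eta R$ from the walls.

In this region $\nabla^2b=O(R^{-2})$. Hence the geodesic projects to within $o(R)$ of a segment $s\mapsto R(b_0+s\xi)$, $s\in[0,1]$, $|\xi|\le K$, until it leaves. For a bad point, the segment $[b_0,b_0+\xi]$ therefore passes within $2\eta$ of a wall. The walls have codimension at least three, so the set of such $\xi$ has measure $O(\eta^2)$.

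Now contract the geodesics toward $m_R$ by a small factor $\epsilon$ depending on $b_0$ and $K$ only. The bad points are sent into a set of volume $O(\eta^2R^{3n})$. As $\operatorname{Ric}=0$, the contraction is almost everywhere injective with Jacobian at least $\epsilon^{4n}$. So the bad points also have volume $O(\eta^2R^{3n})$. By volume doubling, they lie within $\eta'R$ of good points, where $\eta'\to0$ with $\eta$. The distance from $m_R$ to a good point is the distance in $B/W$ up to $o(R)$. Since $d(o,m_R)\le|b_0|R+o(R)$ and $b_0$ is arbitrary, the convergence follows.

For the last assertion, consider the cover of $M$ corresponding to the image of $\pi_1(\cP|_\Omega/W)$. It is complete and contains a copy of $\cP|_\Omega/W$. Its large balls thus have asymptotically the same volume as those of $M$, so it has degree one.
\end{proof}

In what follows, a harmonic section is a harmonic function or a harmonic $(0,1)$-form for one of the complex structures. In both cases the equation is $\nabla^*\nabla u=0$, so $|u|$ is subharmonic. Let $\|u\|_R^2$ be the average of $|u|^2$ over $B(o,R)$.

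Suppose that $R_i\to\infty$ and that $u_i$ are harmonic sections with $\|u_i\|_{2R_i}$ bounded. By the mean value inequality, they are uniformly bounded on smaller balls. After rescaling, and on local universal covers, a subsequence converges smoothly over compact subsets of $B^\circ$. The limit is a harmonic section for the flat metric on $B\times T$, invariant under $T$ and $W$. It is locally bounded, so it extends harmonically across the walls. By Lemma~\ref{har.1}, the norms $\|u_i\|_{sR_i}$ converge to those of the limit for $s<2$. We call such a limit a \textbf{blow-down}.

\begin{lemma}\label{har.2}
\begin{enumerate}
\item[(i)] Let $a>0$ not be an integer. For $R$ large, any harmonic section with $\|u\|_{2R}\le2^a\|u\|_R$ satisfies $\|u\|_R\le2^a\|u\|_{R/2}$.
\item[(ii)] Let $f$ be a harmonic function of polynomial growth. If $f=O(r^m)$ over some open cone of $B^\circ$, where $m\in\bbR$, then $\sup_{B(o,R)}|f|=O(R^m)$. In particular, $f=0$ if $m<0$.
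\end{enumerate}
\end{lemma}
\begin{proof}
If (i) fails, there is a blow-down with $\|u\|_1=1$, $\|u\|_2\le2^a$ and $\|u\|_{1/2}\le2^{-a}$. On Euclidean space, $\log\|u\|_s$ is a convex function of $\log s$, and it is strictly convex unless $u$ is homogeneous. So $u$ is homogeneous of degree $a$, which is impossible.

For (ii), let $N(R)=R^{-m}\sup_{B(o,R)}|f|$, and choose $A>0$ with $N(R)=o(R^A)$. Suppose that $N$ is unbounded. Maximizing $R^{-A}N(R)$ over half-lines gives $R_i\to\infty$ with $N(R_i)\to\infty$ and $N(sR_i)\le s^AN(R_i)$ for $s\ge1$. The blow-down of $f/(R_i^mN(R_i))$ is non-zero by the gradient estimate of \cite{CY}. It is harmonic and vanishes on an open cone, a contradiction.
\end{proof}

\begin{proposition}\label{har.3}
For each $W$-invariant polynomial $Q$ on $\fh_\bbC$, homogeneous of degree $m$, there is a holomorphic section $q_Q$ of $\cO(2m)$ on $\cZ$ which grows at most like the $m$-th power of the distance and satisfies
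$$
q_Q=Q(z)+O(r^{-\infty})\quad\text{over each free cone.}
$$
These sections Poisson commute, depend multiplicatively on $Q$, and are real when $Q$ is.
\end{proposition}
\begin{proof}
Fix $\zeta$ and set $a=m+\frac14$. Let $\cH$ be the space of harmonic functions of growth at most $a$. Let $\cK$ be the space of $(0,1)$-forms of growth at most $a-1$ killed by $\overline\pa$ and $\overline\pa^*$. Let $\cH^0$ and $\cK^0$ be the corresponding spaces of $T$- and $W$-invariant polynomial sections on flat $B\times T$. By \cite{CY}, $\overline\pa$ maps $\cH$ to $\cK$. We claim that
\begin{equation}\label{har.4}
\dim\cK\le\dim\cK^0,\qquad\dim\cH\ge\dim\cH^0.
\end{equation}

We may assume $m\ge1$. Each element of $\cK$ satisfies $\|u\|_{2R}\le2^{a-1/2}\|u\|_R$ for arbitrarily large dyadic $R$. By Lemma~\ref{har.2}(i), it does so for all dyadic $R$ beyond a fixed $R_0$. Hence $\|\cdot\|_R$-orthonormal families in $\cK$ blow down to orthonormal families in $\cK^0$. This gives the first inequality.

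For the second one, transplant $f\in\cH^0$ to $B(o,4R)$ after cutting it off at distance $\eta R$ from the walls. In rescaled terms, the cut-off function has energy $O(\eta)$. The Laplacian of the result is thus small in $H^{-1}$ when $\eta$ is small and $R$ is large, and we can remove it by solving a Dirichlet problem. For $R=2^i$, we obtain in this way spaces of harmonic functions on $B(o,4R)$ that blow down isomorphically to $\cH^0$. Their elements satisfy $\|u\|_{2R}\le2^a\|u\|_R$, hence the same inequality at all dyadic scales down to $R_0$. Orthonormalizing at the scale $R_0$ and letting $i\to\infty$ gives $\dim\cH^0$ independent elements of $\cH$. This proves \eqref{har.4}.

On $T$-invariant forms of the flat model, $\overline\pa$ is the exterior differential in the variables $(\overline z,x)$. By the polynomial Poincar\'e lemma, $\overline\pa:\cH^0\to\cK^0$ is onto, and its kernel is the space $\bbC[z]^W_{\le m}$ of invariant polynomials of degree at most $m$. So by \eqref{har.4}, the holomorphic functions in $\cH$ form a space of dimension at least $\dim\bbC[z]^W_{\le m}$.

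Let $f$ be one of them. Over a free cone, elliptic estimates on local universal covers give $\nabla^jf=O(r^{a-j})$. The orbits of $T$ have bounded size, so the derivatives of $f$ along $T$ are $O(r^{-\infty})$. By the Cauchy--Riemann equations, so are $\pa_xf$ and $\pa_{\overline z}f$. Hence, for $v$ in a chamber, the limit
$$
f_\infty(z)=\lim_{s\to\infty}f(z,x=sv)
$$
exists and is a polynomial in $z$ of degree at most $m$. We have $f=f_\infty(z)+O(r^{-\infty})$ on any closed cone where no $\mu_\ell(z)$ vanishes, because $x$ can be moved there to the ray $\bbR_+v$ without approaching the walls. In particular $f_\infty$ is $W$-invariant. The map $f\mapsto f_\infty$ is injective by Lemma~\ref{har.2}(ii), so it is a bijection onto $\bbC[z]^W_{\le m}$. Let $q_Q(\zeta)$ be the preimage of $Q$.

Now $Q(z)$ is a polynomial of degree $2m$ in $\zeta$. Interpolating at $2m+1$ values of $\zeta$ and using Lemma~\ref{har.2}(ii), we see that $q_Q$ is such a polynomial too, that is, a section of $\cO(2m)$. A point of $B^\circ$ satisfies $\mu_\ell(z)\neq0$ for all but finitely many $\zeta$, so the asymptotics hold over every free cone. The remaining assertions also follow from Lemma~\ref{har.2}(ii).
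\end{proof}

We regard the $q_Q$ together as a map $q$ to $\fh_\bbC/W$ on each fiber of $\cZ$. We denote by $\chi$ the one corresponding to $Q=\frac12\langle z,z\rangle$. By \cite{CY}, its Hamiltonian vector field grows at most linearly. Since $M$ is complete,
\begin{equation}\label{har.5}
\text{the flow }\exp(\nu H_\chi)\text{ is defined for all }\nu\in\bbC.
\end{equation}

\section{Comparison of two manifolds with the same expansion}\label{wave.0}

Let $M$ and $M'$ be as in Theorem~\ref{int.4}. Objects attached to $M'$ carry a prime. We work over $|\zeta|<2$ and often omit $\zeta$ from the notation. A point $z\in\fh_\bbC$ is called regular if no root vanishes on it. The isometry is constructed in five steps.

\subsection*{Step 0: Wave operators}

Fix $v$ in a chamber $C$, and a pointed closed polyhedral cone $C_0\subset C\cup\{0\}$ with $v$ in its interior. A family of points of $\cZ$ over $\Omega$ is \textbf{$v$-outgoing} if, for some $c>0$,
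\begin{itemize}
\item the rays $(z,x+sv)$, $s\ge0$, lie in a fixed free cone and have norm at least $c(r+s)$;
\item $z$ is at distance at least $c$ from the root hyperplanes.
\end{itemize}
The coordinates $p_C$ are defined along such rays. One example is given by $z$ in a compact set of regular points and $x$ large in $C_0$. Another one is the region
\begin{equation}\label{wave.1}
\cV=\{z\in\mathcal C,\ |z|\gg1,\ |x|\le|z|\},
\end{equation}
where $\mathcal C\subset\fh_\bbC$ is a large closed cone, invariant under $W$ and $\bbC^*$, such that $\mathcal C\setminus\{0\}$ is connected and avoids the hyperplanes $\mu_\ell=0$. This region is outgoing for every $v$ lying in a chamber.

On an outgoing family with $r$ large, $q$ has a holomorphic lift $Z=z+O(r^{-\infty})$ to $\fh_\bbC$. Let $\phi_s$ be the flow of $H_{\langle v,Z\rangle}$. In the coordinates $(\zeta,z,\log p_C)$, it is the translation of $\log p_C$ by $sv$ up to an error $O(r^{-\infty})$, uniformly for $s\ge0$. We can therefore define
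\begin{equation}\label{wave.2}
\log P_v=\lim_{s\to\infty}(\log p_C\circ\phi_s-sv)=\log p_C+O(r^{-\infty}).
\end{equation}
The flow is holomorphic, preserves $\sigma$ and has bounded differential in these coordinates. Also $\overline\pa\log p_C$ and $\sigma-dz\wedge d\log p_C$ tend to zero along it. Thus $(\zeta,Z,P_v)$ are holomorphic coordinates in which
$$
\sigma=dZ\wedge d\log P_v,\qquad\chi=\tfrac12\langle Z,Z\rangle.
$$
Since the flows for different $v\in C$ commute, $P_v$ depends only on the chamber of $v$.

Matching these coordinates on $M$ and $M'$ gives a holomorphic symplectic map
\begin{equation}\label{wave.3}
F_v=(Z',P_v')^{-1}\circ(Z,P_v)=\lim_{s\to\infty}\phi'_{-s}\circ\phi_s=\Id+O(r^{-\infty}),
\end{equation}
where the two manifolds are identified through the model. As $\tau$ reverses the flow, $\tau F_v=F_{-v}\tau$ where both sides are defined.

Let $\Phi_v(z,p)$ be the point with $Z=z$ and $P_v=p$. It is defined at first for $z$ regular and $\log|p|$ deep in $C_0$. Set
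$$
D_v=\{z\text{ regular}\ |\ \Re(\nu z)\text{ is interior to }C_0\text{ for some }\nu\in\bbC\}.
$$
By \eqref{har.5}, the formula
$$
\Phi_v(z,p)=\exp(-s\nu H_\chi)\,\Phi_v(z,e^{s\nu z}p),\qquad s\gg0,
$$
extends $\Phi_v$ to a holomorphic map on all of $D_v\times\bbT$. For fixed $z$, this map is injective in $p$, since any two points can be moved together into the coordinate region.

\subsection*{Step 1: The connection formula}

\begin{proposition}\label{wave.4}
If $v$ and $v'$ lie in chambers $C$ and $C'$, then $P_{v'}=S_{CC'}(Z)P_v$ on $\cV$. In particular, $F_v=F_{v'}$ on $\cV$.
\end{proposition}
\begin{proof}
By \eqref{mod.4} and \eqref{wave.2}, the function $\log\big(P_{v'}/S_{CC'}(Z)P_v\big)$ is $O(r^{-\infty})$. It Poisson commutes with $Z$, so it is a holomorphic function of $Z$. On each complex line through the origin, it is then holomorphic near infinity and decays faster than any power. Hence it vanishes.
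\end{proof}

Completeness turns this statement about large $Z$ into one about $Z$ near a root hyperplane. Let $\alpha$ be a root positive on $C$, with reflection $s_\alpha$. Write $v=v_\perp+v_\alpha$ with $\alpha(v_\perp)=0$ and $s_\alpha v_\alpha=-v_\alpha$, and set $z_0=iv_\perp$. By \eqref{int.3}, we can take $v$ and $\zeta$ generic so that, among the $\ell(z_0)$, only $\alpha(z_0)$ vanishes.

Composing \eqref{mod.4} for the chambers $C$ and $s_\alpha C$ with the action of $s_\alpha$ gives a rational map $R_\alpha(z,p)=(s_\alpha z,p^*)$ of the form
\begin{equation}\label{wave.5}
(p^*)^\lambda=\varrho_\lambda(z)\,\alpha(z)^{-2\alpha(\lambda)}\,p^{s_\alpha\lambda}.
\end{equation}
Here $\varrho_\lambda$ is holomorphic and non-zero near $z_0$. The map $R_\alpha$ depends only on the model.

\begin{lemma}\label{wave.6}
For small $\epsilon>0$, we have $\Phi_v(z,p)=\Phi_v(R_\alpha(z,p))$ for all $z$ near $z_0+\epsilon v_\alpha$ and all $p\in\bbT$.
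\end{lemma}
\begin{proof}
For $z=iv_\perp+\epsilon v_\alpha$ with $\epsilon>0$,
$$
\Re((1-i\epsilon)z)=\epsilon v,\qquad\Re((-1-i\epsilon)z)=\epsilon s_\alpha v.
$$
So the positive multiples of these points form a connected subset of $D_v\cap s_\alpha D_v$. For $\epsilon=1$, large multiples lie under $\cV$. There the identity holds on an open set, by Proposition~\ref{wave.4} and the $W$-invariance of the embedding of the model. It persists by analytic continuation.
\end{proof}

\subsection*{Step 2: Holomorphic coordinates over the root hyperplanes}

The coordinates $(Z,P_v)$ break down when $z$ is not regular, so we need another system there.

\begin{lemma}\label{wave.7}
Given $K$ and $N$, there are holomorphic coordinates $(\zeta,\hat z,\hat p)$ with $\hat z-z$ and $\log(\hat p/p_C)$ of order $O(r^{-N})$, which identify an open subset of $\cZ$ with
$$
\cE=\{|\zeta|<2,\ |\hat z|<K,\ \log|\hat p|\in y_0+\operatorname{int}C_0\}
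$$
for some $y_0\in C_0$.
\end{lemma}
\begin{proof}
Let $y=\log|p_C|$, and let $y_j\ge0$ be the linear inequalities defining $C_0$. On the set where all $y_j>0$, consider
$$
\psi=\frac{|\zeta|^2}9+\frac{|z|^2}{9K^2}+\sum_j\frac{R_0}{y_j}.
$$
For the complex structure of the model, its Levi form is bounded below by a multiple of $|y|^{-3}$. On $\{\psi<1\}$, the true complex structure differs from that of the model by $O(|y|^{-\infty})$. So given $N'$, for $R_0$ large the weight $\varphi=\psi-N'\log\sum y_j$ is strictly plurisubharmonic there, with a similar lower bound. Likewise, $|y|^2-\log(1-\psi)$ is a plurisubharmonic exhaustion.

The canonical bundle is trivialized by $d\zeta\wedge\sigma^n$, and the forms $\overline\pa z$ and $\overline\pa\log p_C$ are $O(|y|^{-\infty})$. H\"ormander's theorem \cite[Chapter~VIII, \S6]{De} thus gives corrections to $z$ and $\log p_C$ in $L^2(e^{-\varphi})$ that make them holomorphic. For $N'$ large, interior estimates show that these corrections are $O(r^{-N})$.
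\end{proof}

We will freely replace $y_0$ by $y_0+sv$ with $s$ large. A bounded holomorphic function on $\cE$ has a Laurent expansion
\begin{equation}\label{wave.8}
\sum_{\beta\in\Gamma}f_\beta(\zeta,\hat z)\,\hat p^{-\beta},\qquad\Gamma=\{\beta\in\Lambda\ |\ \langle\beta,C_0\rangle\ge0\}.
\end{equation}
We write $\fm$ for the ideal of those with $f_0=0$, also when $\hat z$ is restricted to a smaller set. Its elements decay exponentially as $\log|\hat p|$ moves in the direction $v$.

Over compact sets of regular points, $Z-\hat z$ and $\log(P_v/\hat p)$ belong to $\fm$. Hence $F_v=\Id+\fm$ there, in the coordinates $(\hat z,\log\hat p)$ of the two manifolds.

\subsection*{Step 3: Extension across the root hyperplanes}

We work near the point $z_0$ of Step~1 and write $P=P_v$. Set $t=\alpha(Z)$, and let $Z_\perp$ be the component of $Z$ in $\ker\alpha$. The stabilizer of $z_0$ in $W$ is $\{1,s_\alpha\}$. So $Z_\perp$ and $h=t^2$ are holomorphic functions of $q$, and they extend across the hyperplane. We use $Z_\perp$ in place of the corresponding component of $\hat z$, and set
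$$
a=\alpha(\hat z),\qquad u=\hat p^{-\alpha^\vee}.
$$

Consider the Hamiltonians $\xi(Z)$ with $\xi\in\Lambda^*$ and $\xi(\alpha^\vee)=0$. Their flows in imaginary time are $2\pi$-periodic where $P$ is defined, hence everywhere. They generate an action of the subtorus of $T$ on which $\alpha^\vee$ is trivial, which is connected because $\alpha^\vee$ is primitive. After averaging $a$ and $\log\hat p$, which changes them by elements of $\fm$, this action is the standard one on $\hat p$. Bounded invariant holomorphic functions are then holomorphic functions of $(Z_\perp,a,u)$. We treat $Z_\perp$ as a parameter.

The function $h$ and its Hamiltonian vector field $H$ are invariant. Therefore
\begin{equation}\label{wave.9}
h=a^2+u\,c(a,u),\qquad H\log\hat p^\lambda=2a\,\alpha(\lambda)+O(u),\qquad Ha=2u\,c+O(u^2),
\end{equation}
where $c$ is holomorphic and $O(u^j)$ denotes a holomorphic multiple of $u^j$. The last formula follows from $Hh=0$ and $Hu=-4au+O(u^2)$. On the other hand,
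\begin{equation}\label{wave.10}
H\log P^\lambda=2t\,\alpha(\lambda),\qquad P/\hat p=1\ \text{ at }u=0,\ a=t.
\end{equation}
The coefficient $c$ is the leading instanton correction. It cannot be absent.

\begin{lemma}\label{wave.11}
At $z_0$, we have $c(0,0)\ne0$.
\end{lemma}
\begin{proof}
Suppose that $c(0,0)=0$, and take $z=z_0+\epsilon v_\alpha$ with $\epsilon$ small, so that $t=\epsilon\alpha(v)$. Over $|u|\le|t|^{3/2}$, the level set $h=t^2$ contains two disjoint graphs $a=\pm t(1+O(|u/t|))$. By \eqref{wave.9} and \eqref{wave.10}, $P$ continues to the first graph with $\log(P/\hat p)=O(|u/t|)$. The same holds on the second graph with $Z$ replaced by $s_\alpha Z$.

Choose $p$ with $\log|p|=sv$, where $e^{-s\langle\alpha^\vee,v\rangle}=|t|^2$. By \eqref{wave.5}, $\log|p^*|=sv+O(1)$. So for $\epsilon$ small, $\Phi_v(z,p)$ lies on the first graph and $\Phi_v(s_\alpha z,p^*)$ lies on the second. This contradicts Lemma~\ref{wave.6}.
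\end{proof}

\begin{proposition}\label{wave.12}
For any $K$, the map $F_v$ extends holomorphically to $\cE$, and $F_v=\Id+\fm$ there.
\end{proposition}
\begin{proof}
We first work near $z_0$. By Lemma~\ref{wave.11}, $(a,h)$ can be used as coordinates in place of $(a,u)$, and $uc=(t-a)(t+a)$. Dividing \eqref{wave.10} and \eqref{wave.9} by $Ha$, we find along the level sets of $h$ that
$$
\frac{\pa}{\pa a}\log\frac{P^\lambda}{\hat p^\lambda}=\frac{\alpha(\lambda)}{t+a}+\text{a holomorphic function of }(a,t).
$$
Hence $P$ continues to these connected level sets as
\begin{equation}\label{wave.13}
P^\lambda=\hat p^\lambda\left(\frac{t+a}{2t}\right)^{\alpha(\lambda)}E_\lambda(a,t),
\end{equation}
with $E_\lambda$ holomorphic near $(0,0)$ and $E_\lambda(t,t)=1$.

Let $\widetilde P$ be given by \eqref{wave.13} with $-t$ in place of $t$. Suppose that $Z$ is as in Lemma~\ref{wave.6}. By continuation from $a=t$ and from $a=-t$, a point of the level set is equal to both $\Phi_v(Z,P)$ and $\Phi_v(s_\alpha Z,\widetilde P)$. By Lemma~\ref{wave.6} and the injectivity of $\Phi_v$ in its second variable,
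\begin{equation}\label{wave.14}
(s_\alpha Z,\widetilde P)=R_\alpha(Z,P).
\end{equation}
This holds on an open set, hence identically.

Since $\alpha$ is primitive, $\Lambda$ has a basis $\lambda_0,\ldots,\lambda_{n-1}$ with $\alpha(\lambda_0)=1$ and $\alpha(\lambda_j)=0$ for $j\ge1$. Set
$$
\pi_j=P^{\lambda_j}+\widetilde P^{\lambda_j},\qquad A=t\,(P^{\lambda_0}-\widetilde P^{\lambda_0})/\pi_0.
$$
Writing $E^\pm=E_{\lambda_0}(a,\pm t)$, we get from \eqref{wave.13}
$$
\frac{\pi_0}{\hat p^{\lambda_0}}=\frac{E^++E^-}2+a\,\frac{E^+-E^-}{2t},\qquad
\frac{A\pi_0}{\hat p^{\lambda_0}}=a\,\frac{E^++E^-}2+t\,\frac{E^+-E^-}2 .
$$
These expressions are holomorphic and even in $t$, so they are holomorphic in $(a,h)$. On $u=0$, they are equal to $1$ and $a$. For $j\ge1$, the quotient $\pi_j/\hat p^{\lambda_j}$ is likewise holomorphic in $(a,h)$. It equals $2$ at the origin, and it equals $1+\varrho_{\lambda_j}$ on $u=0$ by \eqref{wave.14}.

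Thus $(Z_\perp,A,\pi_0,\ldots,\pi_{n-1})$ is a coordinate system on the part of $\cE$ near $z_0$. By \eqref{wave.14}, it is given by rational functions of $(Z,P)$ that depend only on the model. So $F_v$ is the identity in these coordinates. It therefore extends across the hyperplane near $z_0$, and has the form $\Id+\fm$ there.

Now consider the coefficients in \eqref{wave.8} of $F_v-\Id$, with $K$ large. They are holomorphic for $\hat z$ regular, and they extend across one point of each root hyperplane. By Thullen's extension theorem, they extend across all of these hyperplanes. Finally, any bounded set of $\hat z$ lies in a compact family of discs $\{\hat z+\nu v\ |\ |\nu|\le\rho\}$ whose boundaries consist of regular points. The maximum principle, applied to the Fej\'er means of the series, shows that the series converges on that bounded set.
\end{proof}

\subsection*{Step 4: Proof of Theorem~\ref{int.4}}

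\begin{proof}
For $R$ large, let $m\in M$ be close to a point over the collinear configuration $b=(Rv,0,0)$. Along the twistor line of the latter,
$$
z=2R\zeta v,\qquad x=R\,\frac{1-|\zeta|^2}{1+|\zeta|^2}\,v.
$$
The points with $|\zeta|<2$ and $|z|\ge1$ are $v$-outgoing, and those with $|z|\le2$ lie in $\cE$. By \eqref{wave.3} and Proposition~\ref{wave.12}, $F_v$ is thus defined along the part $|\zeta|<2$ of the line of $m$, where it tends to the identity as $R\to\infty$.

The part $\frac12<|\zeta|<2$ lies in $\cV$. There $F_v=F_{-v}=\tau F_v\tau$ by Proposition~\ref{wave.4}. Using $\tau F_v\tau$ on $|\zeta|>\frac12$, we obtain a holomorphic map $F$ defined near the whole line, which commutes with $\tau$ and preserves $\sigma$.

The image of the line is a real holomorphic section of $\cZ'$, and it is $o(1)$-close to a twistor line. Twistor lines have normal bundle $\cO(1)^{2n}$, so by Kodaira's theorem the nearby real sections are twistor lines. This is uniform in $R$, because the geometry near these lines converges smoothly to the flat one. Hence $F(m,\zeta)=(\iota(m),\zeta)$ for a map $\iota$ defined on an open subset of $M$. It preserves $\sigma$ for all $\zeta$, so it preserves the three K\"ahler forms and is a triholomorphic isometry.

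It remains to globalize $\iota$. Fix $\zeta$ with $|\zeta|=1$. On $\cV$, the map $F_v$ does not depend on $v$, so it is $W$-equivariant. It is real analytic and is an isometry on an open set, so it is an isometry on the connected set $\cV/W\subset M$. This set is a union of fibers and $\Omega$ is simply connected. By Lemma~\ref{har.1}, $\pi_1(\cV/W)\to\pi_1(M)$ is therefore onto.

Both metrics are complete and real analytic, so $\iota$ extends to an isometry of the universal covers. By the surjectivity just noted, it descends to a local isometry $M\to M'$. Exchanging the two manifolds gives its inverse.
\end{proof}

\section{The moduli space of monopoles}\label{mono.0}

Let now $G=\U(k)$ with no matter, so that \eqref{int.2} is the Gibbons--Manton potential \eqref{int.1}. We use the following form of Bielawski's theorem \cite[\S7]{Bi1}. The region of $\cM_k$ where the monopoles are at mutual distances at least $R\gg1$ is diffeomorphic to the corresponding part of $\cP/W$, and the two hyperk\"ahler structures differ there by $O(e^{-cR})$. By elliptic regularity, the identification can be chosen so that this holds for all derivatives. Thus $M'=\cM_k$ is asymptotic to the model to infinite order.

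Let $M$ be as in Theorem~\ref{int.5}. We can no longer use the decay to prove Proposition~\ref{wave.4}. We will instead prove Proposition~\ref{wave.12} directly, from the negativity of the line bundles \eqref{mod.5}, and deduce Proposition~\ref{wave.4} from it. First we check that the other constructions survive.

\begin{lemma}\label{mono.1}
After changing $b$ and $\log p_C$ by $O(r^{-\delta})$, Section~\ref{har.0} and Steps 0 and 2 of \S\ref{wave.0} apply to $M$. The coordinates $P_v$ transform by \eqref{mod.5} between the two charts of $\bbP^1$. On $\cV$, we have $P_{v'}=S_{CC'}(Z)P_v\,(1+O(|Z|^{-\delta}))$, where the error is a holomorphic function of $Z$.
\end{lemma}
\begin{proof}
By Definition~\ref{mod.2}, each $\omega_i$ differs from its average over $T$ by $O(r^{-\infty})$. The averages are closed and invariant. On a pair of generators of $T$ they are constant and tend to zero, so they vanish. Since $\Omega$ is simply connected, they have a moment map, which we can normalize to be $b+O(r^{-\delta})$. We use it in place of $b$. Then $z$ is holomorphic and generates the action of $T$, up to $O(r^{-\infty})$. This is all that Section~\ref{har.0} uses.

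Let $\phi_s$ be the flow of $H_{\langle v,z\rangle}$. In the coordinates $(\zeta,z,\log p_C)$, its generator differs from a constant field by $O(r^{-1-\delta})$, which is integrable along the rays of Step~0. So the limit \eqref{wave.2} exists, with no regularity condition on $z$, and equals $\log p_C+O(r^{-\delta})$. The flow is holomorphic and symplectic up to $O(r^{-\infty})$, while $\overline\pa\log p_C$ and $\sigma-dz\wedge d\log p_C$ tend to zero along it. Hence this limit and $z$ are holomorphic Darboux coordinates up to $O(r^{-\infty})$, and Steps 0 and 2 apply to them.

The transformation law is inherited from the model by letting $s\to\infty$. The last assertion is proved as in Proposition~\ref{wave.4}.
\end{proof}

Let $\alpha_1,\ldots,\alpha_{k-1}$ be the simple roots of $C$, and set $\hgt\beta=\frac12\sum_{\alpha>0}\alpha(\beta)$. By \eqref{mod.5}, the coefficient of $\hat p^{-\beta}$ in a section of $\cO(4)$ has degree $4-4\hgt\beta$ over $\bbP^1$. We take $C_0$ so large that the half sum of the positive roots is in its interior and the only non-zero $\beta\in\Gamma$ with $\hgt\beta\le1$ are the $\alpha_i^\vee$. This is possible because the sets $\{\beta\in\Gamma\ |\ \hgt\beta\le1\}$ are finite and decrease to $\{0,\alpha_1^\vee,\ldots,\alpha_{k-1}^\vee\}$ as $C_0$ exhausts $C$.

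We have $\chi=\frac12\langle\hat z,\hat z\rangle+\fm$. Let $\kappa_i$ be the coefficient of $\hat p^{-\alpha_i^\vee}$ in $\chi$ at $\hat z=0$. It does not change when the coordinates are modified by elements of $\fm$. It is thus a holomorphic function on $\bbP^1$, that is, a constant.

\begin{lemma}\label{mono.2}
Let $M'$ be any manifold as in Theorem~\ref{int.5}, and let $\theta\in\bbT$ satisfy $\kappa_i=\theta^{-\alpha_i^\vee}\kappa_i'$ for all $i$. Then the map $F^\theta$ defined by $Z'=Z$ and $P_v'=\theta P_v$ extends holomorphically to $\cE$.
\end{lemma}
\begin{proof}
As at the end of the proof of Proposition~\ref{wave.12}, it suffices to show that the Laurent coefficients of $F^\theta$ are holomorphic for all $\hat z$. Suppose that this is known for heights less than $d$.

Let $F_0$ be the truncation of $F^\theta$ at these heights. The lowest term of the closed form $F_0^*\sigma'-\sigma$ has height at least $d$. Being a sum of non-zero Fourier modes, it is exact. So we can add holomorphic terms of height $d$ to $F_0$ to make it symplectic up to height $d$ included. Up to this height, $F^\theta$ then differs from $F_0$ by the Hamiltonian vector field of a sum $\sum_{\hgt\beta=d}g_\beta\hat p^{-\beta}$, with $g_\beta$ holomorphic for $\hat z$ regular. Since $(F^\theta)^*\chi'=\chi$,
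$$
\langle\beta,\hat z\rangle g_\beta=\pm f_\beta,
$$
where $f_\beta$ is the coefficient of $\hat p^{-\beta}$ in $\chi-F_0^*\chi'$. In particular $f_\beta$ is holomorphic for all $\hat z$.

Another choice of $F_0$ changes $f_\beta$ by a multiple of $\langle\beta,\hat z\rangle$. So the restrictions of $f_\beta$ to $\langle\beta,\hat z\rangle=0$ in the two charts of $\bbP^1$ fit together. They form a section of a line bundle of degree $4-4d$ on a neighborhood of the zero section of $\cO(2)\otimes\beta^\perp$.

The first non-zero Taylor coefficient of this section along the zero section, say of order $j$, is a section of a sum of copies of $\cO(4-4d-2j)$. This forces $d=1$ and $j=0$. But then $\beta=\alpha_i^\vee$ for some $i$, and the coefficient is $\kappa_i-\theta^{-\alpha_i^\vee}\kappa_i'=0$. Hence $f_\beta$ vanishes on the hyperplane, and $g_\beta$ is holomorphic. This completes the induction.
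\end{proof}

\begin{lemma}\label{mono.3}
None of the constants $\kappa_i$ vanishes.
\end{lemma}
\begin{proof}
Suppose that $\kappa_i=0$, and choose $\varpi\in\fh^*$ with $\varpi(\alpha_j^\vee)=\delta_{ij}$. Lemma~\ref{mono.2} applies with $M'=M$ and $\theta=e^{\nu\varpi}$ for all $\nu\in\bbC$. The maps $F^\theta$ form the Hamiltonian flow of $\varpi(Z)$, so this function extends holomorphically to $\cE$.

As in Step~4, $\varpi(Z)$ is then defined near the part $|\zeta|<2$ of a collinear twistor line. It extends by reality to a real section of $\cO(2)$ near the whole line. Its coefficients are the moment maps of a triholomorphic Killing field $X$ on an open subset of $M$ \cite{HKLR}. By \cite{No}, $X$ and its moment maps extend to the universal cover of $M$.

The extended section is a root of a monic polynomial whose coefficients are among the $q_Q$, namely the one whose roots are the $W$-conjugates of $\varpi(Z)$. Hence it grows at most linearly and has finitely many translates under deck transformations. Moment maps are harmonic, so $X$ is bounded by \cite{CY}. As $\operatorname{Ric}=0$, the maximum $f$ of $|X|^2$ over the translates is a bounded subharmonic function on $M$.

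On a closed cone where $z$ is regular, each translate of the section is $\varpi'(z)+O(r^{-\infty})$ for a conjugate $\varpi'$ of $\varpi$. For this translate,
$$
|X|^2=V^{-1}(\varpi',\varpi')+O(r^{-1-\delta})=|\varpi|^2+\sum_{\alpha>0}\frac{\langle\alpha,\varpi'\rangle^2}{|\alpha(b)|}+o(r^{-1}).
$$
Therefore $\sup f>|\varpi|^2$, while the averages of $f$ over large balls tend to $|\varpi|^2$ by Lemma~\ref{har.1}. This contradicts the theorem of Li \cite{Li} that, when $\operatorname{Ric}\ge0$, these averages tend to the supremum for every bounded subharmonic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int.5}]
Take $M'=\cM_k$. By Lemma~\ref{mono.3}, applied to both manifolds, there is $\theta$ as in Lemma~\ref{mono.2}. So $F^\theta$ identifies the regions $\cE$ of the two manifolds.

Fix a root $\alpha$. On $M'$, the wave coordinates continue along the level sets near $z_0$ as in \eqref{wave.13}, and their two branches are related by \eqref{wave.14}. Transporting this to $M$ by $F^\theta$ gives
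$$
\Phi_v=\Phi_v\circ(\theta^{-1}R_\alpha\theta)
$$
on an open set lying over a neighborhood of $z_0+\epsilon v_\alpha$. The analytic continuation in the proof of Lemma~\ref{wave.6} can be run in the opposite direction, and it extends this identity to large $z$.

For large $z$, Lemma~\ref{mono.1} gives the same identity with $\theta^{-1}R_\alpha\theta$ replaced by $R_\alpha$ times a factor $1+O(|z|^{-\delta})$. By the injectivity of $\Phi_v$ in $p$, this factor is the constant by which $\theta^{-1}R_\alpha\theta$ differs from $R_\alpha$. So both are equal to $1$.

It follows that Proposition~\ref{wave.4} holds for the pairs $(v,s_\alpha v)$, and by $W$-equivariance for all pairs of chambers. It also follows that $\theta$ is $W$-invariant. Then $\theta^{\alpha_i^\vee}=1$ for all $i$, so we could have taken $\theta=1$, and Lemma~\ref{mono.2} gives Proposition~\ref{wave.12}. Step~4 uses only these two propositions and the fact that $F_v$ tends to the identity at infinity. It therefore completes the proof.
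\end{proof}

\section{A positive mass theorem}\label{pm.0}

Let $g_0$ be the metric of $\cM_k$, with $k\ge2$. In this section $r$ is the distance to a base point. By Lemma~\ref{har.1}, balls of radius $R$ have volume comparable to $R^{3k}$. Let $\rho_R$ be a cut-off function equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$, with gradient $O(R^{-1})$.

\begin{theorem}\label{pm.1}
Let $(M,g)$ be a complete connected spin manifold whose scalar curvature is non-negative and integrable. Suppose that $M$ is identified with $\cM_k$ outside compact sets, compatibly with the spin structures. Suppose that $\gamma=g-g_0$ satisfies, for some $\beta>\frac{3k-2}2$,
$$
|\gamma|+r|\nabla\gamma|=O(r^{-\beta})\ \text{ everywhere},\qquad\nabla^j\gamma=O(r^{-\beta-j})\ \text{ over each free cone, for all }j.
$$
Then the mass
$$
\mathbf m=\lim_{R\to\infty}\int\langle d\operatorname{tr}\gamma-\operatorname{div}\gamma,\,d\rho_R\rangle
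$$
exists and is non-negative. If $\mathbf m=0$, then $(M,g)$ is isometric to $\cM_k$.
\end{theorem}
\begin{proof}
For the inequality we use Witten's argument \cite{Wi}, in the way Dai \cite{Dai} does for other backgrounds of special holonomy. Let $\psi_0$ be a unit parallel spinor of $g_0$, transplanted to $M$ and cut off on a compact set. Then $\nabla\psi_0=O(r^{-\beta-1})$ is in $L^2$.

Since $g_0$ is Ricci-flat with volume growth of order $3k>2$, Hardy's inequality $\int f^2(1+r)^{-2}\le C\int|df|^2$ holds on $\cM_k$ \cite{Mi2}, hence on $M$. Let $\dot H^1$ be the completion of the compactly supported spinors for the norm $\|\nabla u\|$. By the Lichnerowicz formula, the Dirac operator $\eth:\dot H^1\to L^2$ is injective with closed range. Its cokernel consists of parallel spinors in $L^2$, so it vanishes. We can thus find $u\in\dot H^1$ such that $\psi=\psi_0+u$ satisfies $\eth\psi=0$.

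Integrate the Lichnerowicz formula for $\psi$ against $\rho_R$. The term $u$ contributes nothing at infinity, being a limit of compactly supported spinors. The contribution of $\psi_0$ is the usual one,
$$
\Re\langle\psi_0,(\nabla_e+e\cdot\eth)\psi_0\rangle=\tfrac14(\operatorname{div}\gamma-d\operatorname{tr}\gamma)(e)+O(|\gamma||\nabla\gamma|)
$$
for a unit vector $e$. The quadratic error integrates to $O(R^{3k-2-2\beta})$, which tends to zero. Hence
$$
\frac{\mathbf m}4=\int_M|\nabla\psi|^2+\frac{\operatorname{scal}}4|\psi|^2\ge0.
$$

If $\mathbf m=0$, every parallel spinor $\psi_0$ of $g_0$ gives a parallel spinor $\psi$ of $g$. Integrating $\nabla u=-\nabla\psi_0$ along rays and using Hardy's inequality shows that $u=O(r^{-\beta})$ over free cones, with the corresponding bounds on derivatives. The K\"ahler forms of $g_0$ are linear combinations of bilinear expressions in its parallel spinors. The same expressions in the $\psi$ are parallel $2$-forms for $g$. They satisfy the quaternionic relations at infinity, hence everywhere.

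So $g$ is hyperk\"ahler, and it is asymptotic to the Gibbons--Manton model with error $O(r^{-\beta})$. As $\beta>1$, Theorem~\ref{int.5} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Bi1} R.~Bielawski, \emph{Monopoles and the Gibbons--Manton metric}, Comm. Math. Phys. \textbf{194} (1998), 297--321.

\bibitem{Bi2} R.~Bielawski, \emph{Asymptotic metrics for $\SU(N)$-monopoles with maximal symmetry breaking}, Comm. Math. Phys. \textbf{199} (1998), 297--325.

\bibitem{Bi3} R.~Bielawski, \emph{Complete hyper-K\"ahler $4n$-manifolds with a local tri-Hamiltonian $\bbR^n$-action}, Math. Ann. \textbf{314} (1999), 505--528.

\bibitem{BF} R.~Bielawski and L.~Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, arXiv:2304.08125.

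\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018), 1071--1147.

\bibitem{BDG} M.~Bullimore, T.~Dimofte and D.~Gaiotto, \emph{The Coulomb branch of 3d $N=4$ theories}, Comm. Math. Phys. \textbf{354} (2017), 671--751.

\bibitem{CH} G.~Chalmers and A.~Hanany, \emph{Three dimensional gauge theories and monopoles}, Nuclear Phys. B \textbf{489} (1997), 223--244.

\bibitem{CC1} G.~Chen and X.~Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (I)}, arXiv:1505.01790.

\bibitem{CC2} G.~Chen and X.~Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (II)}, J. Reine Angew. Math. \textbf{756} (2019), 259--284.

\bibitem{CY} S.~Y.~Cheng and S.-T.~Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

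\bibitem{Dai} X.~Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. \textbf{244} (2004), 335--345.

\bibitem{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{Di} Y.~Ding, \emph{An existence theorem of harmonic functions with polynomial growth}, Proc. Amer. Math. Soc. \textbf{132} (2004), 543--551.

\bibitem{FT} C.~Fraser and D.~Tong, \emph{Instantons, three dimensional gauge theories and monopole moduli spaces}, arXiv:hep-th/9710098.

\bibitem{FKS} K.~Fritzsch, C.~Kottke and M.~Singer, \emph{Monopoles and the Sen conjecture: Part I}, arXiv:1811.00601.

\bibitem{GM} G.~W.~Gibbons and N.~S.~Manton, \emph{The moduli space metric for well-separated BPS monopoles}, Phys. Lett. B \textbf{356} (1995), 32--38.

\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om and M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987), 535--589.

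\bibitem{KR} C.~Kottke and F.~Rochon, \emph{Low energy limit for the resolvent of some fibered boundary operators}, Comm. Math. Phys. \textbf{390} (2022), 231--307.

\bibitem{KS} C.~Kottke and M.~Singer, \emph{Partial compactification of monopoles and metric asymptotics}, arXiv:1512.02979.

\bibitem{LWY} K.~Lee, E.~Weinberg and P.~Yi, \emph{The moduli space of many BPS monopoles for arbitrary gauge groups}, Phys. Rev. D \textbf{54} (1996), 1633--1643.

\bibitem{Li} P.~Li, \emph{Large time behavior of the heat equation on complete manifolds with non-negative Ricci curvature}, Ann. of Math. \textbf{124} (1986), 1--21.

\bibitem{Mi1} V.~Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. \textbf{656} (2011), 47--58.

\bibitem{Mi2} V.~Minerbe, \emph{Weighted Sobolev inequalities and Ricci flat manifolds}, Geom. Funct. Anal. \textbf{18} (2009), 1696--1749.

\bibitem{No} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

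\bibitem{SW} N.~Seiberg and E.~Witten, \emph{Gauge dynamics and compactification to three dimensions}, arXiv:hep-th/9607163.

\bibitem{Wi} E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\bibitem{Xu} G.~Xu, \emph{Three circles theorems for harmonic functions}, Math. Ann. \textbf{366} (2016), 1281--1317.

\end{thebibliography}

\end{document}
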